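# Swap Rounding in Batches: Parallel and Low-Recourse Submodular Maximization over Matroids

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the rounding step of monotone submodular maximization under a matroid constraint. Pipage rounding and swap rounding lose nothing, but they perform a long chain of dependent exchanges. This chain has kept the optimal ratio $1-1/e$ out of reach for general matroids when the algorithm must run in parallel or must change its solution rarely.

We show that $O(\varepsilon^{-4}\log(1/\varepsilon))$ batches of exchanges suffice, whatever the rank, to retain a $1-\varepsilon$ fraction of the multilinear value of every monotone submodular function. The method is a batched form of the Poisson swap process of Ganz Rozenman, Kulik, Schwartz and Singh. It yields a $(1-1/e-\varepsilon)$-approximation in $\mathrm{poly}(\log n,1/\varepsilon)$ rounds of value *and* rank queries, improving on $1/2-\varepsilon$. For fixed $\varepsilon$, it also yields a $(1-1/e-\varepsilon)$-approximation with polylogarithmic competitive recourse for chasing submodular objectives under an arbitrary matroid.

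## 1 Introduction

Maximizing a submodular function under a matroid constraint is a basic problem of combinatorial optimization, with maximum coverage and submodular welfare as special cases. The input is a matroid $\mathcal M=(U,\mathcal I)$ with $n$ elements and rank $k$, together with a non-negative monotone submodular function $f$. The goal is an independent set of maximum value. The greedy algorithm achieves $1/2$ [FNW78] and continuous greedy achieves $1-1/e$ [CCPV11]. Polynomially many queries cannot do better [NW78].

The continuous method first finds a point $x$ of the matroid polytope $P$ with a large multilinear value $F(x)=\mathbb E[f(R(x))]$. Here $R(x)$ contains each element $e$ independently with probability $x_e$. Pipage rounding [CCPV11] or swap rounding [CVZ10] then produces an independent set $S$ with $\mathbb E[f(S)]\ge F(x)$. Both procedures choose each exchange in view of the earlier ones. In two settings the fractional problem is solved, and this dependence is the remaining obstacle.

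The first is parallel computation. A near-optimal fractional point can be found in polylogarithmically many rounds [BRS19, CQ19, ENV19]. Rounding makes no queries to $f$, so it is free if only value queries are counted. If matroid queries are counted too, the ratio known in polylogarithmically many rounds is $1/2-\varepsilon$ [BRS19, CQ19].

The second is optimization under change. Buchbinder, Naor and Wajc [BNW25] let the objective and the available elements vary over time, and compare the number of changes an algorithm makes with the offline minimum. They obtain the ratio $1-1/e-\varepsilon$ with optimal competitive recourse for cardinality and partition constraints. For a general matroid, a small move of the fractional point may alter the entire chain of exchanges.

**Our Batched Approach.** Ganz Rozenman, Kulik, Schwartz and Singh [GKSS26] maintain an integral solution, swap single elements at the events of a Poisson process, and measure progress on a random thinning of the solution. We show that a constant fraction of such swaps can be executed at once. The chain of exchanges then shrinks to a length that depends only on $\varepsilon$.

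### 1.1 Our Results

Fix $x\in P$ and a small $\delta>0$, and let $\beta=\delta/(1+\delta)$. The state of the *batch swap process* is an independent set $A$, initially empty. A batch has two steps:

1. **Propose.** Draw $N\sim R(\delta x)$, and let $B$ be a greedy basis of $A\cup N$.
2. **Confirm.** Draw $W\sim R(\delta\mathbf 1)$, and replace $A$ by a greedy basis of $B\cup(A\setminus W)$.

The greedy algorithm scans the elements in a random order. Its distribution is chosen so that the marginals are at least about $(1-\beta)\mathbf 1_A+\beta x$ in the first step, and about $(1-\delta)\mathbf 1_A+\delta\mathbf 1_B$ in the second. The process never queries $f$ and never decomposes $x$ into bases.

**Theorem 1.1.** *Let $x\in P$ and $0<\varepsilon\le1/2$. After $m=O(\varepsilon^{-4}\log(1/\varepsilon))$ batches, the process holds an independent set $S\subseteq\operatorname{supp}(x)$ such that every non-negative monotone submodular $f$ satisfies*
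$$\mathbb E[f(S)]\ge(1-\varepsilon)F(x).\tag{1}$$

The theorem holds however the scanning orders are found. We call a procedure that finds them a *resolver*. Each application comes from a different resolver.

#### 1.1.1 Applications

Our algorithms estimate some probabilities from auxiliary samples. The guarantees below are conditioned on one event that depends only on these samples and has probability at least $1-\zeta$. Here $\zeta>0$ is arbitrary, and we suppress a factor $\log(1/\zeta)$ in the number of samples. Running time counts oracle calls and arithmetic operations.

**Parallel Algorithms.** A round consists of polynomially many simultaneous queries.

**Theorem 1.2.** *Given $x\in P$, an independent set satisfying (1) can be computed in $\mathrm{poly}(1/\varepsilon)\cdot\log n$ rounds of rank queries. The computation between rounds takes polynomial work and parallel time polylogarithmic in $n/\varepsilon$.*

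We combine this with the following result of [BRS19] (see also [CQ19]). In $\mathrm{poly}(\log n,1/\varepsilon)$ rounds of value and rank queries, one can compute a random $x\in P$ with $\mathbb E[F(x)]\ge(1-1/e-\varepsilon)\max_{S\in\mathcal I}f(S)$.

**Corollary 1.3.** *Monotone submodular maximization under a matroid constraint has a randomized $(1-1/e-\varepsilon)$-approximation that uses $\mathrm{poly}(\log n,1/\varepsilon)$ rounds of value and rank queries in total.*

This ratio is optimal. The rank oracle is the usual assumption here, because with an independence oracle even finding a basis requires polynomially many rounds [KUW88].

**Low Recourse.** The *recourse* of sets $S_1,\dots,S_H$ is $\sum_{t\le H}|S_t\triangle S_{t-1}|$, where $S_0=\emptyset$. Input sequences are fixed in advance and revealed online. We write $\Gamma=(\varepsilon^{-1}\log 2k)^{O(m)}$, which is polylogarithmic in $k$ for fixed $\varepsilon$.

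**Theorem 1.4.** *There is a polynomial-time online algorithm that receives $x^1,x^2,\ldots\in P$ and maintains independent sets $S_t\subseteq\operatorname{supp}(x^t)$ satisfying (1) for $x^t$. For every $H$, its expected recourse is at most $\Gamma\sum_{t\le H}\|x^t-x^{t-1}\|_1$, where $x^0=0$.*

In the chasing problem, time $t$ brings a non-negative monotone submodular function $f_t$, a set $E_t\subseteq U$ of available elements, and a target $V_t\ge0$. A *benchmark* is a sequence of independent sets $O_t\subseteq E_t$ with $f_t(O_t)\ge V_t$. We assume that a benchmark exists.

**Theorem 1.5.** *For every matroid, a polynomial-time online algorithm maintains independent sets $S_t\subseteq E_t$ with $\mathbb E[f_t(S_t)]\ge(1-1/e-\varepsilon)V_t$. For every horizon, its expected recourse is at most $O(\Gamma\log n)$ times the recourse of any benchmark.*

Rounding afresh whenever the fractional point moves would cost a factor of order $k$ in place of $\Gamma$. A logarithmic factor is necessary even for cardinality constraints [BNW25]. We do not match that lower bound, since the degree of our polylogarithm depends on $\varepsilon$.

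### 1.2 Our Techniques

**From the Poisson Process to Rounding.** In the process of [GKSS26], all current elements leave at the same rate. The analysis values the state $A$ at time $t$ by $F(t\mathbf 1_A)$, and the growth of $t$ pays exactly for the removals. We use this idea with the incoming elements drawn from a fixed point $x$. We value $A$ by what it would be worth after being thinned and refilled independently for the remaining time.

**Why a Batch Has Two Steps.** Many simultaneous swaps are harmless only if the incoming set and the outgoing set both resemble independent samples. Correlated incoming elements may duplicate each other. Correlated outgoing elements may be the only ones that cover something.

A matroid lets us prescribe one side of a multiple exchange while controlling only the marginals of the other, as in the exchange theorem of Greene and Magnanti [GM75]. We therefore prescribe each side once: the incoming side through $N$, and the outgoing side through $W$. The worst correlation on an uncontrolled side is all-or-nothing. Hence a batch is almost as good as a lottery among doing nothing, thinning slightly, and inserting a small independent sample. Over many batches this lottery averages out.

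**The Resolver.** In parallel, the orders come from multiplicative weights. Online, each element has a slowly changing priority, and a convex potential pays for the changes.

### 1.3 Related Work

The process of [GKSS26] has been adapted to non-monotone objectives [KOSS26] and to bandit feedback [WZ26]. Both adaptations swap one element at a time. Potentials based on random subsets of the solution go back to [FW14], and Poisson processes were used for rounding in [MSS12].

Lemma 2.2(b), and the use of distributions over greedy orders, come from the contention resolution schemes of [CVZ14]. Resolving contention once, in a sample $R(x)$, cannot give (1): it loses a factor $1-1/e$ already in rank one. Our online resolver borrows levels with two thresholds from dynamic matching [BHI15]. Its depth bound resembles the chain decomposition of [FSZ16].

A 2026 preprint titled *Dynamic contention resolution schemes* appears to address low-recourse rounding as well. We know it only from its citation in [FZT26], and we claim no priority for Lemma 4.2 as a statement about contention resolution.

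The fractional algorithm in Section 4.3 follows positive body chasing [BBLS23] and the approximate-or-separate method of [BNW25]. We include its proof for completeness. Work on *consistent* maximization, such as [FZT26], bounds the absolute number of changes per update, which is a different measure.

### 1.4 Organization

Section 2 gives the preliminaries and Section 3 analyzes the process. Section 4 builds the two resolvers and derives the applications. Appendix A proves three standard inequalities.

## 2 Preliminaries

We delete all loops and assume $n\ge2$. Let $r$ be the rank function, so that $P=\{x\ge0:x(X)\le r(X)\text{ for all }X\subseteq U\}$. Let $\mathcal G$ be the class of non-negative monotone submodular functions on $U$. We write $g(S\mid A)=g(S\cup A)-g(A)$.

The *greedy basis* of $Y$ under an ordering consists of the elements of $Y$ that are not spanned by the earlier elements of $Y$. Adding or removing one element of $Y$ changes this basis by at most two elements. If the ordering is by non-increasing weights $w\ge0$, the greedy basis has the maximum weight
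$$\operatorname{opt}_w(Y)=\int_0^\infty r\big(Y\cap\{e:w_e>s\}\big)\,ds .$$

**Definition 2.1 (Greedy Rule).** A *greedy rule* is a distribution over orderings of $U$. Applied to $Y\sim R(q)$, it draws an ordering independently of $Y$ and returns the greedy basis $I$. The *acceptance probability* $a_e$ is the probability that $e$ is not spanned by the earlier elements of $Y$. Thus $\Pr[e\in I]=q_ea_e$.

**Lemma 2.2.** *Let $g\in\mathcal G$, with multilinear extension $G$.*

*(a) [Lov83] Let $z\in[0,1]^U$, and let $S$ be a random set with $\Pr[e\in S]\ge z_e$ for all $e$. Then $\mathbb E[g(S)]\ge\mathbb E[g(\{e:z_e>u\})]$, where $u$ is uniform in $[0,1]$.*

*(b) [CVZ14] Apply a greedy rule to $Y\sim R(q)$. Let $Z\subseteq U$ and $a\in[0,1]$, and suppose $a_e\ge a$ for all $e\in Z$ with $q_e>0$. Then $\mathbb E[g(I\cap Z)]\ge a\,\mathbb E[g(Y\cap Z)]$.*

*(c) Let $x\in[0,1]^U$, and let $z\in[0,1]^U$ be random with $\mathbb E|z_e-x_e|\le\rho x_e$ for all $e$. Then $\mathbb E[G(z)]\ge(1-\rho)G(x)$.*

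## 3 The Batch Swap Process

We fix the parameters
$$\delta=\frac{\varepsilon^2}{40},\qquad \beta=\frac{\delta}{1+\delta},\qquad m=\Big\lceil\frac{\ln(1/\delta)}{\delta\beta}\Big\rceil,\qquad \eta=\frac{\varepsilon}{2m}.$$
Note that $\eta\le\delta\beta$ and $\delta(1-\beta)=\beta$.

A *request* is a pair $(q,c)$ with $q\in[0,1]^U$ and $c\in[\delta,1]^U$. Its *target* is the vector $y$ with $y_e=c_eq_e$. The request is *feasible* if
$$y(X)\le\mathbb E[r(X\cap R(q))]\qquad\text{for all }X\subseteq U.$$
Applying this to the level sets of any $w\ge0$ gives
$$\mathbb E[\operatorname{opt}_w(R(q))]\ge\sum_e w_ey_e.\tag{2}$$

A greedy rule *serves* the request if $a_e\ge(1-\eta)c_e$ whenever $q_e>0$. A *resolver* receives a feasible request, selects a rule that serves it, and applies that rule to a sample $R(q)$. The sample and the random ordering must be independent of the selection and of all earlier calls.

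**Algorithm 1 (Batch Swap).** Set $A\leftarrow\emptyset$. Repeat the following two steps $m$ times, then return $A$.

1. Let $B$ be the resolver's output on the request
$$(q_e,c_e)=\begin{cases}(1,\;1-\beta(1-x_e))&e\in A,\\(\delta x_e,\;1-\beta)&e\notin A.\end{cases}$$
2. Replace $A$ by the resolver's output on the request
$$(q_e,c_e)=\begin{cases}(1,\;1)&e\in A\cap B,\\(1-\delta,\;1)&e\in A\setminus B,\\(1,\;\delta)&e\in B\setminus A,\\(0,\;1)&\text{otherwise.}\end{cases}$$

The two samples are distributed as $A\cup N$ and $B\cup(A\setminus W)$, with $N$ and $W$ as in Section 1.1. The two targets are $(1-\beta)\mathbf 1_A+\beta x$ and $(1-\delta)\mathbf 1_A+\delta\mathbf 1_B$.

**Theorem 3.1.** *Every request of Algorithm 1 is feasible. With any resolver, the output is independent, lies in $\operatorname{supp}(x)$, and satisfies (1).*

Lemma 4.1 shows that every feasible request can be served, so Theorem 3.1 implies Theorem 1.1.

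**Analysis.** We compare a batch with an *ideal step* that ignores the matroid. Put
$$\nu=(1-\eta)\beta,\qquad d_e=\eta+\beta(1-x_e),\qquad D_u=\{e:d_e\ge u\}.$$
The ideal step draws $u$ uniformly from $[0,1]$, $N\sim R(\delta x)$ and $W\sim R(\delta\mathbf 1)$, all independently. It maps $A$ to
$$\hat A=\begin{cases}A\cup N&\text{if }u>1-\nu,\\A\setminus(W\cap D_u)&\text{otherwise.}\end{cases}$$
Since $d_e\le2\beta\le1-\nu$, the set $D_u$ is empty when $u>1-\nu$.

Define $(\mathcal Kg)(A)=\mathbb E[g(\hat A)]$. This is an average of functions of the forms $A\mapsto g(A\cup X)$ and $A\mapsto g(A\setminus X)$. Hence $\mathcal K$ maps $\mathcal G$ into $\mathcal G$. With $j$ batches remaining, $(\mathcal K^jf)(A)$ plays the role that $F(t\mathbf 1_A)$ plays in [GKSS26].

The theorem rests on three lemmas.

**Lemma 3.2.** *If $A$ and $B$ are independent, both requests are feasible.*

**Lemma 3.3.** *If a batch maps $A$ to $A'$, then $\mathbb E[g(A')]\ge(1-\eta)(\mathcal Kg)(A)$ for every $g\in\mathcal G$. The expectation is conditioned on all earlier calls.*

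**Lemma 3.4.** *Every $f\in\mathcal G$ satisfies $(\mathcal K^mf)(\emptyset)\ge(1-\varepsilon/2)F(x)$.*

*Proof of Lemma 3.2.* Fix $X\subseteq U$. For the first request, let $g(S)=r(X\cap(A\cup S))$, so that $g\in\mathcal G$ and $g(\emptyset)=|X\cap A|$. Every independent set $J$ and every set $N$ satisfy
$$\sum_{e\in J}g(e\mid N)\ge g(J\cup N)-g(N)\ge|X\cap J|-g(N).$$
Since $x$ is a convex combination of independent sets, it follows that $\sum_ex_e\,g(e\mid N)\ge x(X)-g(N)$. The event $e\in N$ is independent of $N-e$, so
$$\mathbb E[g(N)]-g(\emptyset)\ge\mathbb E\sum_{e\in N}g(e\mid N-e)\ge\delta\,\mathbb E\sum_ex_e\,g(e\mid N)\ge\delta\big(x(X)-\mathbb E[g(N)]\big).$$
Rearranging gives $\mathbb E[g(N)]\ge(1-\beta)|X\cap A|+\beta x(X)$, as required.

For the second request, let $g(S)=r(X\cap(B\cup S))$. By Lemma 2.2(a),
$$\mathbb E[g(A\setminus W)]\ge(1-\delta)g(A)+\delta g(\emptyset)\ge(1-\delta)|X\cap A|+\delta|X\cap B|.\qquad\square$$

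*Proof of Lemma 3.3.* Submodularity gives
$$g(A')\ge g(A'\cap A)+g(A'\setminus A\mid A).\tag{3}$$
We bound the two terms separately.

*Incoming elements.* Condition on the first call. Apply Lemma 2.2(b) to the second call, with $Z=B\setminus A$ and the function $g(\cdot\mid A)$. It shows that the last term of (3) has conditional expectation at least $(1-\eta)\delta\,g(B\mid A)$. Next apply Lemma 2.2(b) to the first call, with $Z=U\setminus A$. It gives $\mathbb E[g(B\mid A)]\ge(1-\eta)(1-\beta)\,\mathbb E[g(N\mid A)]$. Together,
$$\mathbb E[g(A'\setminus A\mid A)]\ge(1-\eta)\,\nu\,\big(\mathbb E[g(A\cup N)]-g(A)\big).\tag{4}$$

*Surviving elements.* Let $\bar g(S)=\mathbb E_W[g((A\cap S)\cup(A\setminus W))]$. This function lies in $\mathcal G$ and depends only on $S\cap A$. Condition on the first call and apply Lemma 2.2(b) to the second, with $Z=A$. The first term on the right of (3) then has conditional expectation at least $(1-\eta)\bar g(B)$. For each $e\in A$,
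$$\Pr[e\in B]\ge(1-\eta)(1-\beta(1-x_e))\ge1-d_e .$$
So Lemma 2.2(a) gives $\mathbb E[\bar g(B)]\ge\mathbb E[\bar g(A\setminus D_u)]$, and therefore
$$\mathbb E[g(A'\cap A)]\ge(1-\eta)\,\mathbb E[g(A\setminus(W\cap D_u))].\tag{5}$$

The event $u>1-\nu$ contributes exactly $\nu g(A)$ to the expectation on the right of (5). Adding (4) replaces this contribution by $\nu\,\mathbb E[g(A\cup N)]$. The sum is $(1-\eta)(\mathcal Kg)(A)$. $\square$

*Proof of Lemma 3.4.* Run $m$ ideal steps from $\emptyset$. Conditioned on the $m$ values of $u$, the elements evolve independently. The final set is then distributed as $R(z)$ for some vector $z$ that depends on these values. Hence $(\mathcal K^mf)(\emptyset)=\mathbb E[F(z)]$.

Fix an element $e$ and drop it from the subscripts. Its coordinate $z$ starts at $0$. In each step, its increment $\Delta$ equals $\delta x(1-z)$ with probability $\nu$, equals $-\delta z$ with probability $d$, and is zero otherwise. Therefore
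$$\mathbb E[\Delta\mid z]=\delta\beta(x-z)-\delta\eta\big(\beta x(1-z)+z\big),$$
$$\mathbb E[\Delta^2\mid z]\le\delta^2\beta(x^2+2z^2)\le\delta^2\beta\big(5x^2+4(z-x)^2\big).$$

In the expansion of $\mathbb E[(z+\Delta-x)^2\mid z]$, the term involving $\eta$ is $2\delta\eta(x-z)(\beta x(1-z)+z)$. It is non-positive if $z\ge x$. Otherwise it is at most $4\delta\eta x^2\le4\delta^2\beta x^2$. Using $\delta\le1/4$, we obtain
$$\mathbb E[(z+\Delta-x)^2\mid z]\le(1-\delta\beta)(z-x)^2+9\delta^2\beta x^2 .$$
After $m$ steps,
$$\mathbb E[(z-x)^2]\le\big((1-\delta\beta)^m+9\delta\big)x^2\le10\delta x^2=(\varepsilon x/2)^2 .$$
So $\mathbb E|z-x|\le\varepsilon x/2$ in every coordinate, and Lemma 2.2(c) completes the proof. $\square$

*Proof of Theorem 3.1.* Greedy bases are independent, so Lemma 3.2 applies to every request. An element enters only through a sample $N\subseteq\operatorname{supp}(x)$. Let $A_s$ be the state after $s$ batches. For $s=1,\dots,m$, apply Lemma 3.3 to batch $s$ with $g=\mathcal K^{m-s}f$. Chaining these inequalities and using Lemma 3.4 gives
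$$\mathbb E[f(A_m)]\ge(1-\eta)^m(\mathcal K^mf)(\emptyset)\ge(1-\varepsilon/2)^2F(x)\ge(1-\varepsilon)F(x).\qquad\square$$

## 4 Applications

Put $\kappa=\eta/10$ and $\gamma=\delta\kappa$, so that $\gamma\le\kappa c_e$ in every request. For $\theta\in\mathbb R_+^U$, let $\pi_\theta$ be the rule that scans by decreasing $\theta_e+\xi_e$, where the $\xi_e$ are independent and uniform in $(0,1)$. A fixed ordering is such a rule, with distinct integers $\theta_e\le n$. We realize $R(q)$ as $\{e:v_e<q_e\}$, where the $v_e$ are also independent and uniform in $(0,1)$.

**Estimating Acceptance Probabilities.** We only need $\theta$ from a finite set of size $2^{\mathrm{poly}(n,1/\varepsilon)}$: the fixed orderings, and the grid used in Section 4.2. Draw once an auxiliary table of $\mathrm{poly}(n,1/\varepsilon)$ independent copies of $(v,\xi)$.

To estimate $a_e$, first round $q$ down to multiples of $\gamma/(2n)$. This changes $a_e$ by at most $\gamma/2$. Then take the empirical frequency $\tilde a_e$ over the table. By Hoeffding's inequality and a union bound, with probability at least $1-\zeta/2$,
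$$|\tilde a_e-a_e|\le\gamma\qquad\text{simultaneously for all }q,\ \theta\text{ and }e.$$
We fix such a table. For given $q$ and $\theta$, all the estimates together cost one round of rank queries.

### 4.1 Parallel Rounding

**Lemma 4.1.** *A rule serving a given feasible request can be found in $\ell=\lceil\ln n/(\gamma\kappa)\rceil$ rounds of rank queries.*

*Proof.* Restrict attention to the elements with $q_e>0$, and start with weights $w_e=1$. In round $i$, order the elements by non-increasing $w_e/y_e$. Let $a^i_e$ be the acceptance probabilities of this ordering, and put $b^i_e=\tilde a^i_e/c_e$. Then update $w_e\leftarrow w_e\exp(-\gamma b_e^i)$.

Inequality (2), applied to the weights $w_e/y_e$, says that $\sum_ew_ea_e^i/c_e\ge\sum_ew_e$. Hence $\sum_ew_eb_e^i\ge(1-\kappa)\sum_ew_e$. Since $0\le\gamma b_e^i\le\kappa$, we have $\exp(-\gamma b^i_e)\le1-(1-\kappa)\gamma b_e^i$. So each round multiplies the total weight by at most $\exp(-(1-2\kappa)\gamma)$.

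Comparing one final weight with the final total gives, for every $e$,
$$\frac1\ell\sum_{i=1}^{\ell}b_e^i\ge1-2\kappa-\frac{\ln n}{\gamma\ell}\ge1-3\kappa .$$
The uniform distribution over the $\ell$ orderings therefore has $a_e\ge(1-4\kappa)c_e\ge(1-\eta)c_e$. $\square$

*Proof of Theorem 1.2.* Run Algorithm 1 with this resolver. A greedy basis is found in one round, by querying the ranks of all prefixes of the sample. The total is $2m(\ell+1)=\mathrm{poly}(1/\varepsilon)\log n$ rounds. Between rounds, the algorithm only sorts, sums and updates coordinates. Theorem 3.1 gives (1). $\square$

### 4.2 Low-Recourse Rounding

The online resolver draws $v$ and $\xi$ once, and maintains priorities $\theta$, initially zero. The priorities depend on the requests and the table, but never on $v$ or $\xi$.

**Algorithm 2 (Online Resolver).** On receiving a request $(q,c)$:

1. While some $e$ has $\tilde a_e<(1-9\kappa)c_e$, raise $\theta_e$ by $\gamma$.
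2. Then, while some $e$ has $\theta_e>0$ and $\tilde a_e>(1-2\kappa)c_e$, lower $\theta_e$ by $\gamma$.
3. Output the greedy basis of $Y=\{e:v_e<q_e\}$, scanning by decreasing $\theta_e+\xi_e$.

The estimates refer to $\pi_\theta$ and are recomputed after every move.

**Lemma 4.2.** *Let $(q^t,c^t)$ be feasible requests, independent of $v$ and $\xi$, with targets $y^t$. Put $q^0=y^0=0$. Algorithm 2 serves each request in polynomial time. Its expected recourse up to time $H$ is at most*
$$K\sum_{t\le H}\big(\|q^t-q^{t-1}\|_1+\|y^t-y^{t-1}\|_1\big),\qquad\text{where }K=\mathrm{poly}(1/\varepsilon)\cdot\log 2k.$$

We first record how a single priority acts. Let $\tau_e$ be the largest weight $s$ such that the elements of $Y-e$ with $\theta+\xi\ge s$ span $e$. Put $\tau_e=0$ if $Y-e$ does not span $e$. Then $a_e=\Pr[\theta_e+\xi_e>\tau_e]$, and $\tau_e$ is independent of $v_e$ and $\xi_e$. This has three consequences.

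- **(P1)** The probability $a_e$ is non-decreasing and $1$-Lipschitz in $\theta_e$. It is non-increasing in every other priority.
- **(P2)** For $e\in Y$, the value $\operatorname{opt}_{\theta+\xi}(Y)$ equals $\operatorname{opt}_{\theta+\xi}(Y-e)+\max\{0,\theta_e+\xi_e-\tau_e\}$. So the derivative of $\mathbb E[\operatorname{opt}_{\theta+\xi}(Y)]$ with respect to $\theta_e$ is $q_ea_e$.
- **(P3)** Moving $\theta_e$ changes the greedy basis only if $e\in Y$ and $\theta_e+\xi_e$ crosses $\tau_e$. In that case the basis changes by at most two elements. So one move has expected recourse at most $2\gamma q_e$.

The next claim bounds the priorities. Let $h=\lceil\kappa^{-1}\ln(k/(\delta\kappa))\rceil+2$.

**Claim 4.3.** *Let the request be feasible and let $h_0\ge0$. If $a_e\le(1-\kappa)c_e$ whenever $\theta_e>h_0$, then $\max_e\theta_e\le h_0+h$.*

*Proof.* For $j\ge0$, let $L_j=\{e:\theta_e>h_0+j\}$. The elements with $\theta_e+\xi_e>h_0+j+1$ form a prefix of the ordering. This prefix contains $L_{j+1}$ and is contained in $L_j$. Hence the greedy basis $I$ satisfies $|I\cap L_j|\ge r(Y\cap L_{j+1})$. By feasibility,
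$$y(L_{j+1})\le\mathbb E[r(Y\cap L_{j+1})]\le\sum_{e\in L_j}q_ea_e\le(1-\kappa)\,y(L_j).$$
Since $y(U)\le k$ and $q\le y/\delta$, we get $q(L_{h-1})\le(k/\delta)(1-\kappa)^{h-1}<\kappa$.

An element $e\in L_h$ can be preceded only by elements of $L_{h-1}$. As $e$ is not a loop, it would have $a_e\ge1-q(L_{h-1})>1-\kappa$. This contradicts the hypothesis, so $L_h$ is empty. $\square$

*Proof of Lemma 4.2.* By (P1) and the accuracy of the estimates,
$$a_e\le(1-7\kappa)c_e\ \text{ throughout a raise of }e,\qquad a_e\ge(1-4\kappa)c_e\ \text{ throughout a lowering of }e.\tag{6}$$

*Termination.* Assume inductively that $\max_e\theta_e\le h$ when a request arrives. During step 1, any element with priority above $h$ has been raised during this step. By (6) and (P1), it satisfies $a_e\le(1-7\kappa)c_e$. Claim 4.3 with $h_0=h$ therefore keeps all priorities at most $2h$. So $\theta$ stays on the grid $(\gamma\mathbb Z\cap[0,2h])^U$, and each loop makes at most $2hn/\gamma$ moves.

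At the end of step 2, every $e$ with $\theta_e>0$ has $a_e\le(1-\kappa)c_e$. Claim 4.3 with $h_0=0$ restores the bound $\max_e\theta_e\le h$.

*Service.* After step 1, every element has $a_e\ge(1-10\kappa)c_e=(1-\eta)c_e$. Lowering an element preserves this inequality for that element by (6), and for the other elements by (P1).

*Recourse.* Consider the potential
$$\Psi=\mathbb E[\operatorname{opt}_{\theta+\xi}(Y)]-(1-5\kappa)\sum_ey_e\theta_e .$$
It starts at zero and is non-negative by (2). By (P2), $\partial\Psi/\partial\theta_e=q_e\big(a_e-(1-5\kappa)c_e\big)$. So by (6), each move of $e$ decreases $\Psi$ by at least $\kappa\gamma y_e\ge\kappa\gamma\delta q_e$. By (P3), the expected recourse of a move is at most $2/(\kappa\delta)$ times this decrease.

The request changes while all priorities are at most $h$. This raises $\Psi$ by at most $(h+1)\big(\|q^t-q^{t-1}\|_1+\|y^t-y^{t-1}\|_1\big)$. It also toggles $\|q^t-q^{t-1}\|_1$ elements of $Y$ in expectation, each causing recourse at most two. The lemma follows with $K=2+2(h+1)/(\kappa\delta)$. $\square$

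*Proof of Theorem 1.4.* Assign a separate copy of Algorithm 2, with its own $v$ and $\xi$, to each of the $2m$ calls in Algorithm 1. At time $t$, run the calls in order on $x^t$.

Condition on the variables $v,\xi$ of all copies that precede a given copy. That copy's whole request sequence is then fixed, and hence so are its priorities. Its own $v$ and $\xi$ are independent of this conditioning. So at every time it is a resolver in the sense of Section 3, and Theorem 3.1 gives (1).

Let $M_x=\sum_{t\le H}\|x^t-x^{t-1}\|_1$. For one batch, let $M_A$, $M_B$ and $M_{A'}$ be the expected recourse of its input, its proposal and its output. In the first request, $q$ and $y$ are each $1$-Lipschitz in $(\mathbf 1_A,x)$ in the $\ell_1$ norm. In the second, they are each $1$-Lipschitz in $(\mathbf 1_A,\mathbf 1_B)$. Applying Lemma 4.2 conditionally and then averaging gives
$$M_B\le2K(M_A+M_x),\qquad M_{A'}\le2K(M_A+M_B)\le6K^2(M_A+M_x).$$
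The first batch has $M_A=0$. By induction, the final output has expected recourse at most $(12K^2)^mM_x\le\Gamma M_x$. $\square$

### 4.3 Chasing Submodular Objectives

It remains to maintain a good fractional point. We may assume that $1/\varepsilon$ is an integer.

**Lemma 4.4.** *A polynomial-time online algorithm maintains $\bar x^t\in P$, supported on $E_t$, with $F_t(\bar x^t)\ge(1-1/e-5\varepsilon)V_t$. Its total $\ell_1$ movement is $O(\varepsilon^{-1}\log n)$ times the recourse of any benchmark.*

*Proof.* We maintain $x\ge0$, initially zero, and output $\bar x=x/(1+\varepsilon)$. Let $\mu=1/n$. At time $t$, first set $x_e=0$ for all $e\notin E_t$. If $V_t=0$, nothing more is needed.

Otherwise let $g=\min\{f_t/V_t,1\}\in\mathcal G$. Let $G$ be its multilinear extension, and put $\phi(s)=G(s\bar x)$. Apply the following steps, giving priority to the first, until neither applies.

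- **Packing step.** Using submodular function minimization, look for a set $X$ with $x(X)>(1+\varepsilon)r(X)$. If one exists, decrease the quantities $x_e+\mu$ for $e\in X$ at a common exponential rate. Freeze each $x_e$ that reaches zero, and stop when $x(X)=r(X)$.
- **Covering step.** For each $s\in\{\varepsilon,2\varepsilon,\dots,1\}$, compute by sampling a number $b\in[1-\phi(s)-\varepsilon,\,1-\phi(s)]$ and a vector $p\in[0,1]^U$. The vector satisfies $0\le p_e-\nabla_eG(s\bar x)\le\varepsilon/n$ on $E_t$ and is zero elsewhere. If $p\cdot x\le b-\varepsilon$ for some $s$, set $x_e\leftarrow x_e+\lambda p_e(x_e+\mu)$ for all $e$, where $\lambda=\varepsilon/4$.

All estimated quantities lie in $[0,1]$. So $\mathrm{poly}(n,1/\varepsilon,\log t)$ samples make all estimates at time $t$ accurate except with probability $\zeta/(4t^2)$. These failure probabilities sum to less than $\zeta/2$.

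*Value.* When neither step applies, $\bar x\in P$. At every grid point $s$,
$$(1+\varepsilon)(\phi'(s)+\varepsilon)\ge p\cdot x>1-\phi(s)-2\varepsilon ,$$
and hence $\phi'(s)\ge1-4\varepsilon-\phi(s)$. The function $\phi$ is concave [CCPV11], so $\phi(s)-\phi(s-\varepsilon)\ge\varepsilon\phi'(s)$. Thus the quantity $1-4\varepsilon-\phi$ is divided by at least $1+\varepsilon$ from each grid point to the next. It is at most $1$ at $s=0$, so
$$\phi(1)\ge1-4\varepsilon-(1+\varepsilon)^{-1/\varepsilon}\ge1-1/e-5\varepsilon .$$
The value bound follows from $f_t\ge V_t\,g$.

*Movement.* Fix a benchmark, and let $o=\mathbf 1_{O_t}$. Define
$$\Phi=\sum_e\Big((o_e+\mu)\ln\frac{o_e+\mu}{x_e+\mu}-o_e+x_e\Big).$$
Every term is non-negative, and $\Phi$ is initially zero. Let the benchmark move first at each time. At that moment $0\le x_e\le2$, so each changed element increases $\Phi$ by $O(\log n)$. Zeroing an unavailable coordinate makes its term vanish. During a packing step, $\Phi$ changes at rate
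$$\sum_{e\in X:\,x_e>0}(o_e-x_e)\le r(X)-x(X)\le0 .$$

For a covering step, submodularity and $g(O_t)=1$ give
$$p\cdot o\ge\sum_{e\in O_t}\nabla_eG(s\bar x)\ge1-\phi(s)\ge b .$$
Put $C=\mu\sum_ep_e\le1$. Since $\ln(1+\lambda p_e)\ge\lambda(1-\lambda)p_e$, the change in $\Phi$ is at most
$$-\lambda(1-\lambda)(b+C)+\lambda(b-\varepsilon+C)\le\lambda(2\lambda-\varepsilon)=-\varepsilon^2/8 .$$
The step increases $\|x\|_1$ by $\lambda(p\cdot x+C)\le\varepsilon/2$. So the total upward movement is $O(\varepsilon^{-1}\log n)$ times the benchmark's recourse. The downward movement is at most the upward movement.

*Running time.* At the start of each time step $\Phi=O(n\log n)$, which bounds the number of covering steps by $O(\varepsilon^{-2}n\log n)$. Each packing step removes mass at least $\varepsilon$, so the number of packing steps is polynomial too. $\square$

*Proof of Theorem 1.5.* Feed the points of Lemma 4.4 to the algorithm of Theorem 1.4. These points depend only on the input and the auxiliary samples, so they are independent of the rounding's variables $v,\xi$. The sets $S_t$ are independent, lie in $E_t$, and satisfy
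$$\mathbb E[f_t(S_t)]\ge(1-\varepsilon)(1-1/e-5\varepsilon)V_t\ge(1-1/e-6\varepsilon)V_t .$$
The two recourse factors multiply. Rescaling $\varepsilon$ completes the proof. $\square$

## A Proof of Lemma 2.2

Number the elements, and let $X_{<e}$ denote the elements of $X$ numbered before $e$. For $S\subseteq X$, submodularity gives
$$g(S)\ge g(\emptyset)+\sum_{e\in S}g(e\mid X_{<e}),\tag{7}$$
with equality if $S$ is a prefix of $X$.

**(a)** Number the elements by non-increasing $z_e$, and take $X=U$. Then (7) gives $\mathbb E[g(S)]\ge g(\emptyset)+\sum_ez_e\,g(e\mid U_{<e})$. The set $\{e:z_e>u\}$ is a prefix that contains each $e$ with probability $z_e$. So its expected value equals the right-hand side.

**(b)** Apply (7) with $S=I\cap Z$ and $X=Y\cap Z$. Fix $e\in Z$ with $q_e>0$, and condition on $e\in Y$. Both $\Pr[e\in I\mid Y]$ and $g(e\mid X_{<e})$ are non-increasing functions of the product-distributed set $Y-e$. Harris' inequality gives
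$$\mathbb E\big[\mathbf 1_{e\in I}\,g(e\mid X_{<e})\big]\ge a_e\,\mathbb E\big[\mathbf 1_{e\in Y}\,g(e\mid X_{<e})\big].$$
Sum over $e\in Z$. The claim follows from $g(\emptyset)\ge0$ and the equality case of (7) for $S=X$.

**(c)** Put $w_e=\mathbb E[g(e\mid R(x)_{<e})]\ge0$, so that $G(x)=g(\emptyset)+\sum_ex_ew_e$. Monotonicity and submodularity give
$$G(z)\ge G(z\wedge x)\ge g(\emptyset)+\sum_e\min\{z_e,x_e\}\,w_e .$$
Take expectations and use $\mathbb E[\min\{z_e,x_e\}]\ge(1-\rho)x_e$. $\square$
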